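\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{times}
\usepackage{enumerate}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defin}[thm]{Definition}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{mainthm}[thm]{Main Theorem}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Av}{\mathbb{E}}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{A lower bound for the interaction of many cavities,\\
and positive densities that are not Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An incompressible body in $\R^n$ with many microvoids is considered, the elastic energy being
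$\int |Du|^n$. It is proved that this energy is not controlled by the sum of the energies that the
cavities would have in isolation. There are configurations of well separated microvoids for which
that sum and the total volume of the cavities are arbitrarily small, while every deformation
opening the cavities has arbitrarily large energy.

The same mechanism answers, in the negative, the question of the local solvability of $\det Du=f$
in the natural Sobolev space for data bounded away from zero. For every $n\geq 2$ and $1<p<\infty$
there is a function $f\geq 1$ in $L^p$, smooth except at one point, which is not the Jacobian of
any $W^{1,np}$ map near that point. The same is true for $L\log L$ and $W^{1,n}$, so M\"uller's
higher integrability theorem has no converse. For a generic $f\geq 1$ there is no such solution on
any open set. No boundary condition and no invertibility are assumed.

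The proof rests on a lower bound for the cost of one cavity in a stretched matrix: an elongated
cavity is expensive to open, and a round one deflects the material around it.
\end{abstract}

\section{Introduction}

\subsection{Cavitation and self-energy}

When rubber is pulled in all directions at once, microscopic voids inside it grow abruptly to a
visible size. The phenomenon was documented by Gent \& Lindley \cite{GL59}, and Ball \cite{Ball82}
explained it as a bifurcation of radial weak solutions. An existence theory free of symmetry
assumptions was built by M\"uller \& Spector \cite{MS95} and Sivaloganathan \& Spector \cite{SS00}.
To study how cavities interact, Henao \& Serfaty \cite{HS13} proposed to minimize
\begin{equation}\label{eq:model}
 \int_{\B_\eps}|Du|^n\dd x,\qquad
 \B_\eps:=\B\setminus\bigcup_{i=1}^m\overline B_\eps(a_i)\subset\R^n,
\end{equation}
among the incompressible deformations that enlarge the $i$-th void by a given volume $v_i$. Here
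$\B$ will be the unit ball.

In the plane, the radial map $u(x)=\sqrt{|x|^2+v/\pi}\;x/|x|$ opens a single cavity and satisfies
\[
 \int_{|x|>\eps}\big(|Du|^2-2\big)\dd x=v\log\Big(1+\frac{v}{\pi\eps^2}\Big).
\]
Accordingly, in any dimension, we call
\begin{equation}\label{eq:self}
 V:=\sum_i v_i\qquad\text{and}\qquad
 \Sigma:=\sum_i v_i\log\Big(1+\frac{v_i}{|B_\eps|}\Big)
\end{equation}
the total volume and the total \emph{self-energy} of the cavities.

Henao \& Serfaty estimated the interaction of two cavities, and asked for estimates of the minimal
energy in general perforated domains \cite[Sect.~1.3]{HS13}. Ca\~nulef-Aguilar \& Henao
\cite{CH19} treated any fixed number of cavities in the plane. They proved that if the final areas
can be reached through an evolution of disjoint disks, then the minimal energy is at most
$\Sigma+C$ as $\eps\to0$, and they deduced that the cavities become round. Their constant $C$
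depends on the number, the positions and the areas of the cavities. A real specimen contains a very
large number of defects, and so one is led to ask:
\begin{center}\it
Do $V$ and $\Sigma$ control the energy of the body,\\
whatever the number and the arrangement of the cavities?
\end{center}
We show that they do not. The reason is not that the load is large, or that the voids almost touch
each other or the boundary.
\begin{quote}\it
In every dimension there are configurations of well separated microvoids, with $V+\Sigma$ as small
as we wish, that can only be opened with an energy as large as we wish.
\end{quote}
The precise statement, with a rate, is Theorem \ref{th:cav}. With infinitely many voids, the
condition $V+\Sigma<\infty$ does not guarantee that any deformation of finite energy exists
(Corollary \ref{co:infinite}).

\subsection{The equation of Dacorogna \& Moser with integrable data}

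If the volume of each cavity is spread over its void, the problem above becomes that of solving
\begin{equation}\label{eq:jac}
 \det Du=f
\end{equation}
for a density $f\geq1$, and $\Sigma$ plays the role of $\int f\log f$. The upper bounds of
\cite{HS13,CH19} are indeed obtained from methods devised for this equation.

For positive H\"older continuous data, Dacorogna \& Moser \cite{DM90} solved \eqref{eq:jac} with
the optimal gain of one derivative. Its study in Sobolev spaces and for rough data goes back to Ye
\cite{Ye94} and Rivi\`ere \& Ye \cite{RY96}. If $u\in W^{1,np}$, then clearly $f\in L^p$. If
$u\in W^{1,n}$ and $f\geq0$, then $f$ is locally in $L\log L$, by M\"uller's theorem \cite{Mu90}.
The basic question is whether these necessary conditions are sufficient:
\begin{center}\it
Is every $f\geq1$ in $L^p$ locally the Jacobian of a map in $W^{1,np}$?\\
Is every $f\geq1$ in $L\log L$ locally the Jacobian of a map in $W^{1,n}$?
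\end{center}

Three results come close to this question.
\begin{itemize}
\item For $p=\infty$ the answer is negative, at least for bi-Lipschitz solutions, by the theorems
of Burago \& Kleiner \cite{BK98} and McMullen \cite{McM98}.
\item For $p<\infty$, Guerra, Koch \& Lindberg \cite{GKL21} proved that the \emph{Dirichlet
problem}, with $u(x)=x$ on the boundary, generically has no solution with the expected regularity.
This leaves open whether the equation itself can always be solved.
\item The corresponding question in $\R^n$ for data \emph{of arbitrary sign} was raised by Coifman,
Lions, Meyer \& Semmes \cite{CLMS93} in the Hardy space and by Iwaniec \cite{Iw97} in $L^p$. It has
recently been answered in the negative \cite{Har26}.
\end{itemize}
To our knowledge, the local problem for finite $p$ and data bounded away from zero, which is the
case that arises in elasticity and in mass transport, has remained open.
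\emph{We prove that the answer to both questions is negative, for all $n\geq2$ and all finite $p$}
(Theorem \ref{th:jac}). The density can be taken smooth except at one point, and slightly more
integrable than required. In particular, no construction of solutions to \eqref{eq:jac}, by a flow
or otherwise, obeys the natural $L^p$ estimate, even for smooth data $f\geq1$.

\subsection{Round and elongated cavities in a stretched matrix}

Let us describe the mechanism for the planar Dirichlet energy. Take a piece of the body in which
the mean deformation gradient is $F$ and the mean Jacobian, counting the volume of all finer
cavities, is $h$. Suppose that a tiny inclusion in it is expanded by a factor $H$, and so becomes a
cavity of area $v$ and diameter $\rho$. The number $a=\rho^2/v$ measures the elongation of this
cavity. There are two costs:
\[
 a\,v\log H\qquad\text{and}\qquad \frac{|F|^2v}{h\,a}.
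\]
The first is paid near the inclusion. It is the term that makes the cavities round in
\cite{HS13,CH19}. The second is paid in the matrix, because the stretched material lines have to go
around the cavity. It is analogous to the virtual mass of an obstacle in a potential flow
\cite{SS49}, and it favours slender cavities. Whatever the value of $a$, the total is at least
\begin{equation}\label{eq:heur}
 |F|\;\frac vh\;\sqrt{h\log H}.
\end{equation}
This is made rigorous in Lemma \ref{le:one}.

\emph{The important feature of \eqref{eq:heur} is the square root.} Call a generation a family of
cavities that absorbs a fixed proportion of $h$. Per unit area, its self-energy is of order
$h\log H$, while its cost is of order $|F|\sqrt{h\log H}$. We nest $N$ generations, each of
self-energy $1/N$, at finer and finer scales. The costs add up, and so a total self-energy of order
one produces an energy of order $|F|\sqrt N$ (Section \ref{se:cloud}). The stretch $F$ is supplied
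by one large cavity, around which these clouds of small cavities are placed (Section
\ref{se:shells}).

The idea of accumulating small losses over many scales comes from \cite{BK98,McM98}. Adding voids
in successive dilute steps is the differential scheme of the theory of composites, which was
applied to cavitation by Lopez-Pamies, Idiart \& Nakamura \cite{LIN11}. The use of Baire's theorem
follows \cite{GKL21}. What is new is the lower bound \eqref{eq:heur} and its iteration.

\section{Notation and preliminaries}

\subsection{General notation}

We fix $n\geq2$ and $1\leq p<\infty$, and set
\[
 q:=np,\qquad \beta:=\frac{pq}{p+1}\geq1 .
\]
The letters $c$ and $C$ denote positive constants that depend only on $n$ and $p$. We write $B_r(x)$
for an open ball, $B_r:=B_r(0)$, and $Q:=(-\frac12,\frac12)^n$. The partition of $Q$ into $j^n$
congruent cubes is denoted by $\mathcal Q_j$, and $\Av_j$ is the operator that replaces a function
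by its mean value on each of these cubes.

Matrices carry the Euclidean norm. Since $q\geq2$,
\begin{equation}\label{eq:convex}
 |F+G|^q\geq|F|^q+q|F|^{q-2}F\cdot G+c\big(|F|^{q-2}|G|^2+|G|^q\big).
\end{equation}

\subsection{Function spaces}

In order to treat $L^p$ and $L\log L$ together, we define
\[
\begin{array}{llll}
 \omega(t):=t^{p-1},\quad & A(t):=t^p, & \ell(t):=\log(e+t) & \text{if }p>1,\\[0.4em]
 \omega(t):=\log t, & A(t):=t\log(e+t),\quad & \ell(t):=\log\log(e^e+t)\quad & \text{if }p=1 .
\end{array}
\]
For $t\geq1$ we have $\omega(t)\leq t^p$, $A(t)\geq1$ and $\ell(t)\geq1$.

All maps take values in $\R^n$. We use two standard inequalities, valid for almost every $s<R$. The
first is Morrey's inequality on spheres: if $u\in W^{1,r}(B_R)$ is continuous, with $r=n$ or $r=q$,
then
\begin{equation}\label{eq:morrey}
 \big(\diam u(\partial B_s)\big)^r\leq C s^{r-n+1}\int_{\partial B_s}|Du|^r .
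\end{equation}
The second is the isoperimetric inequality (see \cite{Mu90}): if $u\in W^{1,n}(B_R)$, then
\begin{equation}\label{eq:iso}
 \Big|\int_{B_s}\det Du\dd x\Big|^{\frac{n-1}{n}}\leq C\int_{\partial B_s}|Du|^{n-1}.
\end{equation}

\subsection{Maps with positive Jacobian}

Let $u\in W^{1,n}(\Omega)$ with $\det Du>0$ a.e. By a theorem of Vodop'yanov \& Gol'dshtein
\cite{VG76}, $u$ is continuous (see also \cite[Ch.~5]{FG95}). Let $B$ be a ball with
$\overline B\subset\Omega$. The mollifications of $u$ converge uniformly and in $W^{1,n}$ on $B$, so
the formula for the degree of smooth maps gives
\begin{equation}\label{eq:degree}
 \int_B\psi(u)\det Du\dd x=\int_{\R^n}\psi(y)\deg(u,B,y)\dd y,
 \qquad \psi\in C_c\big(\R^n\setminus u(\partial B)\big).
\end{equation}
The degree vanishes outside the convex hull of $u(\partial B)$. As $\det Du>0$, it follows from
\eqref{eq:degree} that $u(B)$ lies in this convex hull. Hence
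\begin{equation}\label{eq:monotone}
 \diam u(B)\leq\diam u(\partial B).
\end{equation}
Together with \eqref{eq:morrey}, this gives a modulus of continuity:
\begin{equation}\label{eq:modulus}
 \big(\diam u(B_s(x))\big)^n\log\frac Rs\leq C\int_\Omega|Du|^n
 \qquad\text{if } s<R \text{ and } B_R(x)\subset\Omega .
\end{equation}

\subsection{The cost of a density}

For a ball $B$ and $f\in L^1(B)$ set
\[
 \E(f,B):=\inf\Big\{\int_B|Du|^q\dd x:\ u\in W^{1,q}(B),\ \det Du=f\text{ a.e.}\Big\},
\]
with $\inf\emptyset=\infty$. By scaling, for $\Lambda,r>0$,
\begin{equation}\label{eq:scaling}
 \E(\Lambda f,B)=\Lambda^p\,\E(f,B),\qquad \E\big(f(\cdot/r),rB\big)=r^n\,\E(f,B).
\end{equation}
We recall two classical properties of the Jacobian on $W^{1,n}$ (see \cite{Ball77}). Its integral
over a ball depends only on the trace of the map. And if $u_j\rightharpoonup u$ in $W^{1,n}$, then
$\det Du_j\to\det Du$ in the sense of distributions. By weak compactness, the latter implies that
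\begin{equation}\label{eq:lsc}
 \E(f,B)\leq\liminf_{j\to\infty}\E(f_j,B)
 \qquad\text{if } f_j\to f \text{ in the sense of distributions.}
\end{equation}

\subsection{Cavitation configurations}

\begin{defin}\label{de:conf}
A \emph{configuration} consists of a radius $\eps\in(0,\frac14)$, points
$a_1,\ldots,a_m\in B_{1/2}$ at mutual distances at least $4\eps$, and volumes
$v_1,\ldots,v_m>0$. A map $u\in W^{1,n}(\B_\eps)$ \emph{opens} the configuration if $\det Du=1$
a.e.\ and
\begin{equation}\label{eq:opens}
 \int_{B_\eps(a_i)}\det D\tilde u\dd x=|B_\eps|+v_i,\qquad i=1,\ldots,m,
\end{equation}
for one (hence every) extension $\tilde u\in W^{1,n}(\B)$ of $u$.
\end{defin}

The integral in \eqref{eq:opens} is the volume enclosed by the image of $\partial B_\eps(a_i)$,
counted with the degree. For the invertible deformations of \cite{HS13,CH19}, whose degree is $0$
or $1$, it is the volume of the cavity. We require neither invertibility nor a boundary condition,
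which only strengthens the lower bounds.

Every configuration is opened by a diffeomorphism that equals $\lambda x$ on $\partial\B$, where
$(\lambda^n-1)|\B|=V$. Indeed, choose a smooth $f\geq1$ that equals $1$ outside the voids and has
the integrals in \eqref{eq:opens}, apply \cite{DM90} to $\lambda^{-n}f$, and multiply the resulting
map by $\lambda$.

\section{The cost of one cavity in a stretched matrix}

Given $0<h\leq1$, $H\geq2$ and $0<\eps<\frac12$, set
\begin{equation}\label{eq:inclusion}
 P:=\eps Q,\qquad v:=\frac{\eps^n(H-h)}{1-\eps^n},\qquad
 g_{h,H,\eps}:=(h-v)+v\,\eps^{-n}\chi_P .
\end{equation}
This density equals $H$ on the inclusion $P$ and $h-v$ on the rest of $Q$, and its mean value is
$h$. Note that
\begin{equation}\label{eq:v}
 \tfrac12H\eps^n\leq v\leq2H\eps^n .
\end{equation}

\subsection{The two costs}

\begin{lem}\label{le:one}
There are constants $c_0\in(0,1]$ and $H_0\geq2$, depending only on $n$ and $p$, with the following
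property. For every $M\geq H_0$ there is $\eps_0>0$ such that, if
\[
 M^{-1}\leq h\leq1,\qquad H_0\leq H\leq M,\qquad 0<\eps<\eps_0,
\]
then $v\leq h/2$, and every $u\in W^{1,q}(Q)$ with $\det Du=g_{h,H,\eps}$ whose mean gradient
$F:=\int_QDu$ satisfies $|F|^{4n}\leq H$ obeys
\begin{equation}\label{eq:one}
 \int_Q|Du|^q\dd x-|F|^q\ \geq\ \sigma|F|^\beta,
 \qquad \sigma:=c_0\,\frac vh\,\big(h\,\omega(H)\big)^{\frac1{p+1}} .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:v}, $v\leq h/2$ if $\eps_0$ is small. Then $h':=h-v>0$, so $u$ has positive Jacobian
and is continuous. Write $g=g_{h,H,\eps}$, normalize $\int_Qu=0$, and set $w(x):=u(x)-Fx$. Let $X$
be the left-hand side of \eqref{eq:one}. Since $Dw$ has mean zero, \eqref{eq:convex} gives
\begin{equation}\label{eq:X}
 X\geq c\int_Q\big(|F|^{q-2}|Dw|^2+|Dw|^q\big)\dd x .
\end{equation}
Whatever the choice of $c_0\leq 1$, the right-hand side of \eqref{eq:one} is at most $C_M\eps^n$,
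where $C_M$ depends only on $n$, $p$ and $M$. We may therefore assume that
\begin{equation}\label{eq:smallX}
 X\leq C_M\eps^n .
\end{equation}
Set
\[
 B:=B_{1/4},\qquad y_0:=u(0),\qquad \rho:=\diam u(P)>0,\qquad a:=\rho^n/v .
\]

\emph{Step 1: the cavity is covered once.} We claim that if $\eps_0$ is small, then
$\overline B_{2\rho}(y_0)$ does not meet $u(\partial B)$ and $\deg(u,B,\cdot)=1$ on it.

Otherwise there is a sequence of counterexamples $(\eps,h,H,u)$ satisfying \eqref{eq:smallX}, with
$\eps\to0$. Along a subsequence $F\to F_\infty$. By \eqref{eq:X}, \eqref{eq:smallX} and Poincar\'e's
inequality, $u\to F_\infty x$ in $W^{1,q}(Q)$. Hence
$\det F_\infty=\lim\int_Q\det Du\geq M^{-1}$. By \eqref{eq:modulus} the convergence is uniform on
$\overline B$. Thus, from some index on, a fixed neighbourhood of the origin misses $u(\partial B)$
and has degree one. Moreover $y_0\to0$ and $\rho\to0$. This is a contradiction, and the claim is
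proved.

By \eqref{eq:degree},
\begin{equation}\label{eq:push}
 \int_B\psi(u)\,g\dd x=\int_{\R^n}\psi\dd y
 \qquad\text{for all continuous $\psi$ supported in }\overline B_{2\rho}(y_0).
\end{equation}
Fix $\zeta\in C_c^\infty(B_2)$ with $0\leq\zeta\leq1$ and $\zeta=1$ on $\overline B_1$. Since
$u(P)\subset\overline B_\rho(y_0)$, the choice $\psi(y)=\zeta((y-y_0)/\rho)$ yields
\begin{equation}\label{eq:rho}
 H\eps^n\leq C\rho^n .
\end{equation}

\emph{Step 2: the cost near the inclusion.} Let $n\eps<s<H^{1/(2n)}\eps$. Then
$P\subset B_s\subset B$ if $\eps_0$ is small. By \eqref{eq:rho},
\[
 2s|F|\leq2H^{3/(4n)}\eps\leq\rho/2
\]
provided $H_0$ is large. Using \eqref{eq:monotone} we obtain
\[
 \diam w(\partial B_s)\geq\diam u(\partial B_s)-2s|F|\geq\rho/2 .
\]
Apply \eqref{eq:morrey} to $w$ and integrate in $s$. By \eqref{eq:X},
\[
 X\geq c\rho^q\int_{n\eps}^{H^{1/(2n)}\eps}s^{n-1-q}\dd s .
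\]
We may assume $H_0\geq n^{4n}$, so that the ratio of the two limits is at least $H^{1/(4n)}\geq2$.
If $p=1$ the integral is at least $c\log H$. If $p>1$ it is at least
$c\,\eps^{n(1-p)}\geq c(H/v)^{p-1}$, by \eqref{eq:v}. Since $\rho^q=a^pv^p$, in both cases
\begin{equation}\label{eq:core}
 X\geq c\,a^p\,v\,\omega(H).
\end{equation}

\emph{Step 3: the cost in the matrix.} We may assume $F\neq0$. Choose a unit vector $\xi$ with
$|F\xi|\geq|F|/\sqrt n$, and set
\[
 b:=\frac{F\xi}{|F\xi|},\qquad
 \phi(y):=b\cdot(y-y_0)\;\zeta\Big(\frac{y-y_0}{\rho}\Big).
\]
Then $|D\phi|\leq C$ everywhere and $D\phi=b$ on $u(P)$. Recall that $g=h'+v\eps^{-n}\chi_P$.
Applying \eqref{eq:push} to the components of $D\phi$, which have integral zero, and then to
$|D\phi|^2$, we find
\begin{equation}\label{eq:moments}
 \int_BD\phi(u)\dd x=-\frac{v}{h'}\,b,
 \qquad
 \int_B|D\phi(u)|^2\dd x\leq\frac{C\rho^n}{h'} .
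\end{equation}
On the other hand, $\phi\circ u$ vanishes near $\partial B$, so its derivative in the direction
$\xi$ has integral zero:
\[
 0=\int_BD\phi(u)\cdot(F\xi+Dw\,\xi)\dd x
  =-\frac v{h'}|F\xi|+\int_BD\phi(u)\cdot Dw\,\xi\dd x .
\]
The Cauchy--Schwarz inequality and \eqref{eq:moments} now give
\[
 \int_B|Dw|^2\dd x\geq c\,\frac{|F|^2v^2}{h'\rho^n}\geq c\,\frac{|F|^2v}{ha}.
\]
By \eqref{eq:X},
\begin{equation}\label{eq:matrix}
 X\geq c\,\frac{|F|^qv}{ha}.
\end{equation}

Finally, multiply \eqref{eq:core} by the $p$-th power of \eqref{eq:matrix}. The elongation $a$
cancels, and
\[
 X^{p+1}\geq c\,|F|^{pq}\Big(\frac vh\Big)^{p+1}h\,\omega(H),
\]
with $c$ independent of $M$. This is \eqref{eq:one}.
\end{proof}

\subsection{Stability under finer cavities}

We shall place further inclusions in the matrix, at a much smaller scale. The next lemma shows that
the cost \eqref{eq:one} persists, and that it is already paid by the averages of $Du$ at that
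smaller scale. This is what allows the costs of different scales to be added.

\begin{lem}\label{le:robust}
Let $h$, $H$, $\eps$ and $\sigma$ be as in Lemma \ref{le:one}, with $1/\eps$ an odd integer, and let
$\eta>0$. There is a multiple $j$ of $1/\eps$ with the following property. If $u\in W^{1,q}(Q)$,
$\Av_j\det Du=g_{h,H,\eps}$, and $F:=\int_QDu$ satisfies $|F|^{4n}\leq H$, then
\[
 \int_Q|\Av_jDu|^q\dd x+\eta\int_Q\big(1+|Du|^q\big)\dd x\ \geq\ |F|^q+\sigma|F|^\beta .
\]
\end{lem}

\begin{proof}
Note that $g:=g_{h,H,\eps}$ is constant on the cubes of $\mathcal Q_j$ whenever $j$ is a multiple of
$1/\eps$. Suppose that for every such $j$ there is a map $u_j$, with mean gradient $F_j$, that
violates the inequality. The right-hand side is bounded, and hence so is $\eta\int_Q|Du_j|^q$.
After subtracting constants and passing to a subsequence, $u_j\rightharpoonup u$ in $W^{1,q}(Q)$ and
$F_j\to F:=\int_QDu$, with $|F|^{4n}\leq H$.

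For $\varphi\in C_c^\infty(Q)$,
\[
 \Big|\int_Q\varphi\,(\det Du_j-g)\dd x\Big|
 \leq\|\varphi-\Av_j\varphi\|_\infty\,\|\det Du_j-g\|_{L^1}\to0 .
\]
Therefore $\det Du=g$. In the same way $\Av_jDu_j\rightharpoonup Du$ in $L^q$. By weak lower
semicontinuity,
\[
 \int_Q|Du|^q\dd x+\eta\leq|F|^q+\sigma|F|^\beta ,
\]
which contradicts Lemma \ref{le:one}.
\end{proof}

\section{Clouds of cavities}\label{se:cloud}

\begin{proposition}\label{pr:cloud}
For every sufficiently large $N\in\N$ there is a piecewise constant function $g$ on $Q$ such that
\begin{equation}\label{eq:cloud-size}
 g\geq e^{-3N},\qquad \omega(\max g)\leq e^{2N},\qquad \int_Qg\dd x=e^{-N},\qquad
 \int_{\{g\geq1\}}g\,\omega(g)\dd x\leq4,
\end{equation}
and such that every $u\in W^{1,q}(Q)$ with $\det Du=g$ satisfies
\begin{equation}\label{eq:cloud}
 1+\int_Q|Du|^q\dd x\ \geq\ c\,N^{\frac p{p+1}}\,\Big|\int_QDu\dd x\Big|^\beta .
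\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the levels.} Let $M\geq e^{2N}$ be such that $\omega(M)\geq e^{2N}$. Fix $\eps$
smaller than the corresponding $\eps_0$ of Lemma \ref{le:one}, with $1/\eps$ an odd integer. Start
from $h_1:=e^{-N}$. As long as $h_k\geq e^{-2N}$, define $H_k$ by
\begin{equation}\label{eq:Hk}
 h_k\,\omega(H_k)=\frac1N ,
\end{equation}
let $v_k$ and $\sigma_k$ be the numbers \eqref{eq:inclusion} and \eqref{eq:one} associated with
$(h_k,H_k,\eps)$, and set
\[
 h_{k+1}:=h_k-v_k .
\]
We have $e^{N/2}\leq e^N/N\leq\omega(H_k)\leq e^{2N}$, and so
\begin{equation}\label{eq:Hrange}
 e^{N/(2p)}\leq H_k\leq M .
\end{equation}
Thus Lemma \ref{le:one} applies at every step if $N$ is large. In particular
$\delta_k:=v_k/h_k\leq\frac12$.

Since $v_k\geq\eps^n$, the process stops after a finite number $K$ of steps, with
$\frac12e^{-2N}\leq h_{K+1}<e^{-2N}$. From $h_{k+1}=(1-\delta_k)h_k$ and
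$\delta_k\leq-\log(1-\delta_k)\leq2\delta_k$ we obtain
\[
 \frac N2\leq\sum_{k=1}^K\delta_k\leq2N .
\]
By \eqref{eq:Hk}, $\sigma_k=c_0\delta_kN^{-1/(p+1)}$. Hence
\begin{equation}\label{eq:S}
 \frac{c_0}2N^{\frac p{p+1}}\ \leq\ S:=\sum_{k=1}^K\sigma_k\ \leq\ 2N .
\end{equation}

\emph{Step 2: the density.} Let $j_k$ be the integer given by Lemma \ref{le:robust} for
$(h_k,H_k,\eps)$ and $\eta=1/K$. Set $J_1:=1$ and $J_{k+1}:=j_kJ_k$. We define by induction
functions $g_k$, constant on the cubes of $\mathcal Q_{J_k}$, and unions $I_k$ of such cubes, so
that $g_k=h_k$ outside $I_k$.

Let $g_1:=h_1$ and $I_1:=\emptyset$. On $I_k$ put $g_{k+1}:=g_k$. On each cube of
$\mathcal Q_{J_k}$ outside $I_k$, let $g_{k+1}$ be the copy of $g_{h_k,H_k,\eps}$ obtained by
translating and dilating the variable. Let $I_{k+1}$ be the union of $I_k$ with the new inclusions.

Set $g:=g_{K+1}$ and $I:=I_{K+1}$. Each step preserves the mean value on the cubes where it acts,
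so
\begin{equation}\label{eq:mart}
 \Av_{J_k}g=g_k\qquad\text{for all }k .
\end{equation}
The first three properties in \eqref{eq:cloud-size} follow. Also $I=\{g\geq1\}$, whence
$|I|\leq e^{-N}$. The inclusions of step $k$ have total measure at most $\eps^n$. By \eqref{eq:v}
and \eqref{eq:Hk},
\[
 \int_Ig\,\omega(g)\dd x\leq\sum_k2v_k\,\omega(H_k)=\frac2N\sum_k\delta_k\leq4 .
\]

\emph{Step 3: adding the costs.} Let $u\in W^{1,q}(Q)$ with $\det Du=g$, and write
\[
 E:=\int_Q|Du|^q,\qquad F_k:=\Av_{J_k}Du,\qquad T:=e^{N/(8q)},\qquad
 G_k:=\{|F_k|\leq T\}\setminus I_k .
\]
The set $G_k$ is a union of cubes of $\mathcal Q_{J_k}$, and $T^{4n}\leq H_k$ by
\eqref{eq:Hrange}. In view of \eqref{eq:mart}, Lemma \ref{le:robust} applies on each of these
cubes, after the rescaling $x\mapsto J_k\,u(x_0+x/J_k)$ about its center $x_0$, which preserves
gradients. On the remaining cubes we use Jensen's inequality. Adding up,
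\[
 \int_Q|F_{k+1}|^q-\int_Q|F_k|^q\ \geq\ \sigma_k\int_{G_k}|F_k|^\beta-\frac{1+E}K .
\]
Since $\int_Q|F_k|^q\leq E$ for every $k$, summing over $k$ gives
\begin{equation}\label{eq:sum}
 1+2E\geq\sum_{k=1}^K\sigma_k\int_{G_k}|F_k|^\beta .
\end{equation}

Little is lost outside $G_k$. Indeed, $q-\beta=q/(p+1)$, so H\"older's inequality yields
\[
 \int_{Q\setminus G_k}|F_k|^\beta
 \leq T^{\beta-q}E+|I|^{\frac1{p+1}}E^{\frac p{p+1}}
 \leq2e^{-\frac N{8(p+1)}}(1+E).
\]
For large $N$ this is at most $(1+E)/S$, by \eqref{eq:S}. On the other hand, $\beta\geq1$, and
hence $\int_Q|F_k|^\beta\geq|\int_QDu|^\beta$. Inserting both estimates in \eqref{eq:sum} we arrive
at
\[
 2+3E\geq S\,\Big|\int_QDu\dd x\Big|^\beta .
\]
Together with \eqref{eq:S}, this proves \eqref{eq:cloud}.
\end{proof}

\section{A large cavity surrounded by clouds}\label{se:shells}

The bound \eqref{eq:cloud} is useful where the material is stretched. We now force a stretch by
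placing a large volume in the middle of the cloud. Let $U:=\{1<|x|<2\}$, and extend the function
$g$ of Proposition \ref{pr:cloud} periodically to $\R^n$.

\begin{lem}\label{le:shell}
For every sufficiently large $N$ there is $j\in\N$ such that every $u\in W^{1,q}(B_2)$ with
\begin{equation}\label{eq:shell-hyp}
 \det Du(x)=g(jx)\ \text{ a.e.\ in }U,\qquad \int_{B_1}\det Du\dd x\geq|B_1|
\end{equation}
satisfies $\int_U|Du|^q\dd x\geq cN^{1/n}$.
\end{lem}

\begin{proof}
Let $E$ be the lower limit, as $j\to\infty$, of the infimum of $\int_U|Du|^q$ under
\eqref{eq:shell-hyp}. It suffices to prove that $1+E\geq cN^{1/n}$, and we may assume $E<\infty$.
Along a subsequence, choose maps $u_j$ satisfying \eqref{eq:shell-hyp} with $\int_U|Du_j|^q\to E$.
Subtract constants, and redefine $u_j$ in $B_1$ by means of a bounded extension operator from
$W^{1,q}(U)$ to $W^{1,q}(B_2)$. This does not change $\int_{B_1}\det Du_j$. Passing to a further
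subsequence, $u_j\rightharpoonup u$ in $W^{1,q}(B_2)$.

If $\varphi\in C_c^\infty(B_2)$ is nonnegative and equals $1$ on $B_1$, then
$\int\varphi\det Du_j\geq|B_1|$, and the same follows for $u$. Hence $\int_{B_s}\det Du\geq|B_1|$
for all $s\in(1,2)$. By \eqref{eq:iso},
\begin{equation}\label{eq:stretch}
 \int_U|Du|^{n-1}\dd x\geq c .
\end{equation}

Let $F_j$ be the mean value of $Du_j$ on each cube $j^{-1}(z+Q)$, $z\in\Z^n$, contained in $U$, and
let $F_j=0$ elsewhere. Then $F_j\rightharpoonup Du$ in $L^q(U)$. Apply \eqref{eq:cloud} on each of
these cubes, add, and use weak lower semicontinuity. This gives
\begin{equation}\label{eq:two-norms}
 \int_U|Du|^\beta\dd x\leq CN^{-\frac p{p+1}}(1+E),\qquad \int_U|Du|^q\dd x\leq E .
\end{equation}

If $\beta\geq n-1$, then \eqref{eq:stretch} and H\"older's inequality give $\int_U|Du|^\beta\geq c$.
Therefore $1+E\geq cN^{p/(p+1)}\geq cN^{1/n}$.

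If $\beta<n-1$, write $n-1=\vartheta\beta+(1-\vartheta)q$, where
\[
 1>\vartheta=\frac{(p+1)(q-n+1)}{q}\geq\frac{p+1}{np}.
\]
By \eqref{eq:stretch}, \eqref{eq:two-norms} and H\"older's inequality,
$c\leq N^{-\vartheta p/(p+1)}(1+E)\leq N^{-1/n}(1+E)$.
\end{proof}

It remains to raise the density above $1$. For $p>1$ this costs nothing, by homogeneity. For $p=1$
it multiplies the self-energy per unit volume of the central cavity by a factor of order $N$. We
compensate for this by filling $N$ dyadic shells with clouds, instead of one.

\begin{thm}\label{th:finite}
For every sufficiently large $N$ there is a function $f_N\geq1$, with $f_N-1\in C_c^\infty(B_1)$,
such that
\begin{equation}\label{eq:finite}
 \ell(\max f_N)\leq CN\qquad\text{and}\qquad
 \E(f_N,B_1)\geq cN^{1/n}\int_{B_1}A(f_N)\dd x .
\end{equation}
If $p=1$, then in addition
\begin{equation}\label{eq:mass}
 \int_{B_1}f_N\dd x\leq\frac CN\int_{B_1}A(f_N)\dd x .
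\end{equation}
\end{thm}

\begin{proof}
Let $\nu:=1$ if $p>1$ and $\nu:=N$ if $p=1$. With $j$ as in Lemma \ref{le:shell}, define on
$B:=B_{2^\nu}$
\[
 \tilde f(x):=
 \begin{cases}
  1 & \text{if } x\in B_1,\\
  2^{-ni}\,g(2^{-i}jx) & \text{if } x\in2^iU,\quad i=0,\ldots,\nu-1 .
 \end{cases}
\]
If $\det Du=\tilde f$, then each of the maps $x\mapsto u(2^ix)$ satisfies \eqref{eq:shell-hyp}. The
values $i\geq1$ occur only for $q=n$, and then this change of variables preserves the energy.
Hence $\E(\tilde f,B)\geq c\,\nu N^{1/n}$.

Set $\Lambda:=e^{(n+3)N}$ and $f:=\Lambda\tilde f$. By \eqref{eq:cloud-size}, $f\geq1$ and
$\ell(\max f)\leq CN$. By \eqref{eq:scaling},
\[
 \E(f,B)\geq c\,\Lambda^p\,\nu N^{1/n}.
\]
We claim that $\int_BA(f)\leq C\Lambda^p\nu$. If $p>1$, then $\int_Qg^p\leq5$ by
\eqref{eq:cloud-size}, and the claim follows. If $p=1$, then
\[
 \int_Bf\dd x\leq C\Lambda(1+Ne^{-N})\leq C\Lambda .
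\]
Moreover, $\log(e+f)\leq CN$ on $B_1$, and $\log(e+f(x))\leq CN+\log_+g(2^{-i}jx)$ on $2^iU$. Thus
\[
 \int_BA(f)\dd x\leq CN\int_Bf\dd x+C\Lambda N\int_Qg\log_+g\dd x\leq C\Lambda N ,
\]
as claimed. In this case also $\int_BA(f)\geq|B_1|\Lambda\log\Lambda\geq cN\int_Bf$.

So $f$ satisfies \eqref{eq:finite} and, if $p=1$, \eqref{eq:mass}, with $B$ in place of $B_1$. By
\eqref{eq:scaling} these inequalities are invariant under dilations of the variable, and we may
replace $B$ by $B_1$. Finally, approximate $f$ almost everywhere by functions in
$1+C_c^\infty(B_1)$ with values in $[1,\max f]$. By \eqref{eq:lsc} and dominated convergence, the
inequalities hold for one of these functions, with other constants.
\end{proof}

By a \emph{copy of $f_N$ on the ball $D=B_r(x_0)$} we mean the function $f_N((x-x_0)/r)$. It
satisfies \eqref{eq:finite} and \eqref{eq:mass} with $D$ in place of $B_1$.

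\section{Positive densities that are not Jacobians}

\begin{mainthm}\label{th:jac}
Let $n\geq2$ and $1\leq p<\infty$.
\begin{enumerate}[\upshape (i)]
\item Let $0\leq\alpha<\frac1n$ and $0<\theta\leq1$. There is $f\in C^\infty(\R^n\setminus\{0\})$,
with $f\geq1$ everywhere and $f=1$ outside $B_{1/2}$, such that
\[
 \int_{\{f>1\}}A(f)\,\ell(f)^\alpha\dd x\leq\theta
\]
and such that the equation $\det Du=f$ has no solution $u\in W^{1,np}(B_r,\R^n)$ for any $r>0$.
\item Let $\Omega\subset\R^n$ be open and bounded. Let $Y$ be the complete metric space of the
functions $f\geq1$ in $L^p(\Omega)$ if $p>1$, and in $L\log L(\Omega)$ if $p=1$. For all $f$ outside
a meagre subset of $Y$, the equation $\det Du=f$ has no solution $u\in W^{1,np}(B,\R^n)$ on any ball
$B\subset\Omega$.
\end{enumerate}
\end{mainthm}

\begin{remarks}\
\begin{enumerate}
\item The density in (i) belongs locally to $L^p(\log L)^\alpha$ if $p>1$, and to
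$L\log L\,(\log\log L)^\alpha$ if $p=1$.
\item The obstruction lies in the arrangement of the values of $f$, and not in their size. Let
$f^*$ be the radially decreasing rearrangement of $f$ in $B_1$, and let $\mu(r)$ be its mean value
on $B_r$. The map $u(x)=\mu(|x|)^{1/n}x$ has Jacobian $f^*$ and satisfies $|Du(x)|^n\leq C\mu(|x|)$.
It lies in $W^{1,np}(B_1)$ by Hardy's inequality, or by its $L\log L$ version if $p=1$.
\item We do not claim that the exponent $1/n$ is optimal, and we prove no sufficient condition for
solvability in $W^{1,np}$.
\end{enumerate}
\end{remarks}

\begin{proof}[Proof of Theorem \ref{th:jac}]
(i) For $k\geq2$ let $\theta_k:=\theta\,|B_{2^{-k-2}}|$, so that $\sum_k\theta_k\leq\theta$. Let
$N_k$ be a large integer. Take a copy $f$ of $f_{N_k}$ on a ball $D_k$ centered at
$(2^{-k},0,\ldots,0)$, with the radius chosen so that
\[
 \int_{D_k}A(f)\,\ell(f)^\alpha\dd x=\theta_k .
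\]
The integrand is at least $1$, so the radius is at most $2^{-k-2}$. Hence the balls $D_k$ are
disjoint, lie in $B_{1/2}$, and accumulate only at the origin. Put $f=1$ outside them. By
\eqref{eq:finite},
\[
 \E(f,D_k)\geq c\,N_k^{\frac1n-\alpha}\,\theta_k ,
\]
which is at least $1$ if $N_k$ is large enough. Every ball $B_r$ contains infinitely many of the
$D_k$, and therefore $\E(f,B_r)=\infty$.

(ii) For $k\in\N$ and a ball $B\subset\Omega$ with rational center and radius, let
\[
 Y_{B,k}:=\{f\in Y:\ \E(f,B)\leq k\}.
\]
Every $f\in Y$ that admits a solution on some ball belongs to one of these countably many sets.
They are closed by \eqref{eq:lsc}, so it suffices to show that they have empty interior.

Let $f\in Y$ and let $\theta>0$ be small. Define $f'\in Y$ by replacing $f$ with a copy of $f_N$ on
a ball $D$ concentric with $B$, where the radius is such that $\int_DA(f')=\theta$. Then
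$|D|\leq\theta$, and so $D\subset B$. By \eqref{eq:finite}, $\E(f',B)\geq cN^{1/n}\theta>k$ if $N$
is large. On the other hand,
\[
 \int_\Omega A(|f-f'|)\dd x\leq\theta+\int_DA(f)\dd x\to0\qquad\text{as }\theta\to0 .
\]
Since $A(2t)\leq CA(t)$, this means that $f'\to f$ in $Y$.
\end{proof}

\section{Lower bound for the interaction energy}

We return to the cavitation problem \eqref{eq:model}. In this section $p=1$, and $V$ and $\Sigma$
are as in \eqref{eq:self}.

\begin{mainthm}\label{th:cav}
Let $n\geq2$, $L\geq4$ and $0<\theta\leq1$. For every sufficiently large $H$ there is a
configuration, in the sense of Definition \ref{de:conf}, such that
\begin{itemize}
\item $|a_i-a_j|\geq L\eps$ for all $i\neq j$;
\item $v_i\leq H|B_\eps|$ for all $i$;
\item $V+\Sigma\leq\theta$;
\item every map $u$ that opens the configuration satisfies
\[
 \int_{\B_\eps}|Du|^n\dd x\ \geq\ c\,\theta\,(\log\log H)^{1/n},
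\]
where $c>0$ depends only on $n$.
\end{itemize}
\end{mainthm}

\begin{remarks}\
\begin{enumerate}
\item Under the boundary condition $u(x)=\lambda x$ we have $(\lambda^n-1)|\B|=V\leq\theta$. The
effect therefore occurs at arbitrarily small displacements of the boundary.
\item There is no conflict with \cite{HS13,CH19}, where the number of cavities is fixed as
$\eps\to0$. Here that number is very large, and $\Sigma$ may be much smaller than $V|\log\eps|$.
\end{enumerate}
\end{remarks}

\begin{proof}[Proof of Theorem \ref{th:cav}]
Let $\gamma:=L^n/|B_1|$. By \eqref{eq:finite}, $\max f_N\leq\exp(e^{CN})$. Hence, for large $H$, we
can choose $N\geq c\log\log H$ with $\gamma\max f_N\leq H$. Let $f$ be a copy of $f_N$ on a ball $D$
centered at the origin, extended by $1$, with the radius such that
\[
 \int_DA(f)\dd x=\theta\,|B_{1/4}|\leq\frac\theta4 .
\]
Then $D\subset B_{1/4}$ and $\E(f,D)\geq c\,\theta N^{1/n}$.

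Tile $\R^n$ by cubes of side $L\eps$. Let $Q_1,\ldots,Q_m$ be those on which $f$ is not identically
$1$, let $a_i$ be the center of $Q_i$, and set
\[
 v_i:=\int_{Q_i}(f-1)\dd x .
\]
For small $\eps$ this is a configuration, and $|a_i-a_j|\geq L\eps$. The ratio $v_i/|B_\eps|$ is
$\gamma$ times the mean value of $f-1$ on $Q_i$, so it is at most $H$. The function
$t\mapsto t\log(1+\gamma t)$ is convex on $[0,\infty)$, and $1+\gamma(f-1)\leq(1+\gamma)f$. By
Jensen's inequality,
\[
 V+\Sigma\leq\big(1+\log(1+\gamma)\big)\int_Df\dd x+\int_DA(f)\dd x .
\]
By \eqref{eq:mass} this is at most $\theta$ when $H$, and with it $N$, is large.

It remains to prove the lower bound for small $\eps$. Let $E$ be the lower limit, as $\eps\to0$, of
the infimum of the energies of the maps that open these configurations. We may assume $E<\infty$.
Along a sequence $\eps\to0$, choose such maps $u_\eps$ with energies tending to $E$. The annuli
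$\{\eps<|x-a_i|<2\eps\}$ are disjoint. Extend $u_\eps$ from each annulus into its void, using a
fixed extension operator on the unit scale together with Poincar\'e's inequality. This gives
$\tilde u_\eps\in W^{1,n}(\B)$ with
\[
 \int_\B|D\tilde u_\eps|^n\dd x\leq C\int_{\B_\eps}|Du_\eps|^n\dd x .
\]
The functions $\det D\tilde u_\eps$ are bounded in $L^1(\B)$. By \eqref{eq:opens}, they have the
same integral as $f$ on every cube of the tiling contained in $\B$. Hence they converge to $f$ in
the sense of distributions, and \eqref{eq:lsc} gives
\[
 CE\geq\E(f,D)\geq c\,\theta N^{1/n}.
\]
Any sufficiently small $\eps$ therefore yields the required configuration.
\end{proof}

Definition \ref{de:conf} and the sums \eqref{eq:self} make sense also for countably many voids
$B_{\eps_i}(a_i)$ of different radii, with the balls $B_{2\eps_i}(a_i)$ disjoint and the extension
in \eqref{eq:opens} taken one void at a time.

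\begin{cor}\label{co:infinite}
For every $n\geq2$ and $\theta\in(0,1]$ there is a countable configuration in $\B$, accumulating
only at the origin, that satisfies $V+\Sigma\leq\theta$ and is not opened by any map with
$Du\in L^n$.
\end{cor}

\begin{proof}
Dilating a configuration by a factor $r$, with the volumes multiplied by $r^n$, multiplies $V$,
$\Sigma$ and the minimal energy by $r^n$. For $k\geq2$, place in the ball of radius $2^{-k-2}$
centered at $(2^{-k},0,\ldots,0)$ a dilated configuration from Theorem \ref{th:cav}. Choose $H$,
depending on $k$, so large that the energy needed in this ball is at least $1$. The balls are
disjoint, so the total energy is infinite, while
$V+\Sigma\leq\theta\sum_k2^{-n(k+2)}\leq\theta$.
\end{proof}

\end{document}
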